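\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\fa}{\mathfrak a}
\newcommand{\p}{\partial}
\newcommand{\na}{\nabla}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\avg}{\operatorname{avg}}
\newcommand{\step}[1]{\medskip\noindent\emph{#1}}

\begin{document}

\title[Blow-up and branching]{Blow-up and branching of axially symmetric Navier--Stokes flows in a region touching the axis}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a bounded domain of revolution, smooth except at the one point where it touches the axis, and a smooth axially symmetric initial velocity for which the unforced Navier--Stokes equations with the Navier slip condition blow up in finite time. The solution continues with the energy equality. It is singular on a set of times whose Hausdorff dimension can be made arbitrarily close to Leray's bound $1/2$, and at every time in this set another solution with the energy equality branches off. Thus Leray--Hopf solutions with smooth data and no force need not be unique.
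\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

We study the regularity and uniqueness of solutions of the Navier--Stokes equations
\begin{equation}\label{ns}
\p_tv+v\cdot\na v+\na P=\Delta v,\qquad \dv v=0
\end{equation}
in a bounded domain $D\subset\bR^3$, under the Navier slip condition
\begin{equation}\label{slip}
v\cdot \mathbf n=0,\qquad (\bS v\,\mathbf n)_{tan}=0\quad\text{on }\p D,\qquad \bS v=\tfrac12(\na v+\na v^T).
\end{equation}
Let $V(D)$ be the space of divergence free $H^1$ fields tangent to the smooth part of $\p D$, and put $\fa(v,\phi)=2\int\bS v:\bS\phi$. A \emph{Leray--Hopf solution} is a field $v\in L^\infty_tL^2\cap L^2_tV$, weakly continuous in $L^2$, such that
\[
\tfrac{d}{dt}\langle v,\phi\rangle+\fa(v,\phi)+\langle v\cdot\na v,\phi\rangle=0\quad(\phi\in V),\qquad
\|v(t)\|_2^2+2\int_0^t\fa(v,v)\le\|v(0)\|_2^2 .
\]

In cylindrical coordinates $(r,\theta,x_3)$, an axially symmetric field has the form $v=b+v_\theta e_\theta$, with meridional part $b=v_re_r+v_3e_3$ and components independent of $\theta$. Then \eqref{ns} becomes the axially symmetric system (ASNS)
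\begin{equation}\label{asns}
\begin{cases}
\p_tb+b\cdot\na b+\na P=\Delta b+r^{-1}v_\theta^2\,e_r,\qquad \dv b=0,\\
\p_t(rv_\theta)+\dv(rv_\theta\, b)=\dv\big(r^2\na(v_\theta/r)\big),
\end{cases}
\end{equation}
and \eqref{slip} gives the Neumann condition for the angular velocity $v_\theta/r$.

Without swirl, solutions in $\bR^3$ are regular \cite{La,UY}. With swirl, regularity is known in domains away from the axis \cite{La2,AS}. Near the axis it is known under the bound $|v|\le C/r$ \cite{CSTY,KNSS}, under a bound on the scaled energy \cite{Se}, or under logarithmic decay of $\Gamma=rv_\theta$ \cite{LZ,Wei,Pa}. Zhang \cite{Zh} obtained global bounded solutions of ASNS with \eqref{slip} and large data in a cusp touching the axis, and raised the question of the scale invariant case. Outside a cone, global regularity was then proved for small $\Gamma$, with further conditions on the data and the angle, in \cite{LPYZZZ} for the Navier--Hodge--Lions condition and in \cite{LYZ} for \eqref{slip}. The latter paper leaves open whether large data blow up.

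In the other direction, blow-up with a smooth force was recently obtained in \cite{OAI}; see also \cite{LR}. According to \cite{GYSHA}, Alp\"oge and Buckmaster have announced a computer-assisted proof of unforced blow-up. Forced solutions with countably many singular times appear in \cite{GG}. Non-uniqueness is known below the energy class \cite{BV}. For Leray--Hopf solutions it is known with a singular force \cite{ABC} or with singular initial data \cite{HWY,HQSZ}. The classical scenario, recalled for instance in \cite{IJP}, is that an unforced smooth flow becomes singular and then splits into several Leray--Hopf solutions. We realize this scenario for ASNS with the boundary condition of \cite{Zh}, in a domain of the following kind.

\begin{definition}\label{dom}
A \emph{self-similar region} is a bounded, connected, open set $D_*\subset\bR^3$, invariant under rotation about the $x_3$ axis, such that $0\in\p D_*$, the boundary is $C^\infty$ away from $0$, $C^{-1}r\le x_3\le Cr$ in $D_*$, and $D_*$ coincides near $0$ with $K^{-1}D_*$ for some $K>1$.
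\end{definition}

\begin{theorem}\label{main}
Let $\epsilon\in(0,1/2)$. There are a self-similar region $D_*$, a time $T_1>0$, and a smooth, divergence free, axially symmetric field $v_0$, satisfying \eqref{slip} and vanishing near the origin, with an axially symmetric Leray--Hopf solution $v$ on $[0,T_1]$ that has the following properties.
\begin{itemize}
\item[(a)] There is $T_*\in(0,T_1)$ such that $v$ is bounded on $D_*\times[0,t]$ for each $t<T_*$, and $\limsup_{t\uparrow T_*}\|v(t)\|_\infty=\infty$. Every Leray--Hopf solution with data $v_0$ equals $v$ on $[0,T_*]$.
\item[(b)] There is a compact set $E\subset[T_*,T_1)$, of Hausdorff dimension greater than $\frac12-\epsilon$, such that $v$ is unbounded in every neighborhood of $(0,T)$ for each $T\in E$.
\item[(c)] For each $T\in E$ there is an axially symmetric Leray--Hopf solution $v^T$ on $[0,T_1]$ which equals $v$ on $[0,T]$ and differs from $v$ at a sequence of times decreasing to $T$. In particular, $v_0$ has a continuum of Leray--Hopf solutions.
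\item[(d)] The solutions $v$ and $v^T$ belong to $C([0,T_1];L^2)$, satisfy the energy equality, and have bounded scaled energy: $\sup_{t,s>0}s^{-1}\int_{D_*\cap\{|x|<s\}}|v(x,t)|^2dx<\infty$.
\end{itemize}
\end{theorem}

The theorem has three consequences. First, the regularity problem for ASNS with \eqref{slip} has a negative answer in the class of scale invariant regions touching the axis. By (d) the singularities are of type I, which is impossible at interior points \cite{Se}. The difference comes from the boundary relation $\p_{\mathbf n}\Gamma=2\mathbf n_r\Gamma/r$, which produces $\Gamma$ on walls with $\mathbf n_r>0$. In \cite{Zh,LYZ} such walls stay away from the axis, while here they occur at every scale. Second, smooth data, zero force and the energy equality together do not determine the flow. Third, the Leray--Scheffer bound $1/2$ for the dimension of the singular times \cite{Le,Sch} cannot be lowered by an argument valid in all self-similar regions. These regions do support the inequalities of Korn, Hardy and Sobolev, and a local theory of strong solutions (Section 4).

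Our region is infinitely connected and is not Lipschitz at the origin. The theorem does not decide regularity or uniqueness in $\bR^3$, in a smooth domain, or in the exterior of a cone.

We now outline the proof. The meridian section of $D_*$ is a network of thin channels, arranged in similar stages that accumulate at the origin. It consists of chambers, in which the fluid rotates almost rigidly, joined by narrower necks. Section 2 shows that ASNS then follows a system of ordinary differential equations, uniformly over all stages. In Section 3 we design the system. Each stage stores angular momentum slowly. At a threshold it discharges through a self-priming centrifugal pump, and one discharge makes the next stage fire almost $K$ times. This produces the set $E$. A second, much lighter chain of pumps can either stay idle or carry a signal outward from the origin, and this produces the branching. Section 4 contains the linear estimates and the local theory.

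The idea of building a self-replicating machine out of fluid, with delayed and abrupt transfers of energy, is due to Tao \cite{Tao}. Our network equations resemble the thermosyphon models of \cite{We}, with centrifugal force in place of buoyancy; for flows in thin tube structures see \cite{PP}. Non-uniqueness through a disturbance arriving from infinitely small scales appears in \cite{JS}, and for shell models in \cite{Ma,Pa2}. Selecting a solution by a perturbation at the cutoff scale is also used in \cite{HQSZ}.

A few conventions are used throughout. For axially symmetric integrands, $dx=r\,dr\,dx_3$, and fluxes carry the same weight $r$. The \emph{units of stage $n$} are obtained by multiplying lengths by $K^n$, times by $K^{2n}$ and velocities by $K^{-n}$, which preserves \eqref{ns}. We write $q^\pm=\max(\pm q,0)$.

\section{Solutions on approximating domains and their reduction to a network}

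\subsection{Networks}

\begin{definition}\label{net}
A \emph{network} is a number $K\ge2$ and an infinite graph, possibly with multiple edges, with the following structure.

(i) The graph is drawn without crossings in a vertical strip. From top to bottom it is divided into finite stages $n=0,1,2,\dots$. Stage $n\ge1$ is joined to stage $n-1$ by exactly three edges, the \emph{links}, which count as part of stage $n$. The stages $n\ge1$, with all their data, are copies of one another.

(ii) Each vertex $j$ has an inertia $I_j>0$. Each edge $\ell$ has a conductance $\kappa_\ell>0$ and, if it is not a link, a squared radius $y_\ell>0$.

(iii) A spanning tree is given, consisting of a spanning tree of each stage and one link of each stage $n\ge1$. Every other edge $\ell$ is called \emph{throttled}. It forms a cycle with the tree and carries a number $\pi_\ell\ge0$. We call it \emph{open} if $\pi_\ell>0$ and \emph{closed} otherwise. Links and edges of stage $0$ are not open. The cycles of the open edges are oriented, share no edge, and do not cross at common vertices.
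\end{definition}

Let $\tau_n=\Lambda K^{-2n}$, where $\Lambda$ will be chosen later. The unknowns are angular velocities $X_j$, measured in the units of their own stage. In stage $n$ a prime denotes differentiation in the \emph{slow time} $\tau=t/\tau_n$. The edges of the cycle of an open edge $\ell$ carry the flux
\begin{equation}\label{flux}
q=\pi_\ell\sum_{j\in\text{cycle}}X_j^2\,(y_j^{out}-y_j^{in}),
\end{equation}
where $y_j^{in}$ and $y_j^{out}$ belong to the edges by which the cycle enters and leaves $j$. On all other edges $q=0$. With $\beta(s)=s/(e^s-1)$ and $\beta(0)=1$, the \emph{network system} is
\begin{equation}\label{ode}
\begin{aligned}
I_jX_j'&=\sum_{\ell\text{ into }j}J_\ell-\sum_{\ell\text{ out of }j}J_\ell,\\
J_\ell&=y_\ell(q^+X_i-q^-X_j)+\kappa_\ell\,\beta(y_\ell|q|/\kappa_\ell)(X_i-X_j)\qquad\text{for }\ell:i\to j.
\end{aligned}
\end{equation}
The second line is the Scharfetter--Gummel flux. Units change across a link: the value $X_i$ of the earlier stage enters $J_\ell$ as $K^{-2}X_i$, and $J_\ell$ enters the equation for $X_i$ as $K^{-1}J_\ell$.

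We keep only the stages $0,\dots,m$ and consider $0\le t\le\tau_0$. Initially $X_j=0$, except at one vertex $j_0$ of stage $0$, where a positive value is prescribed. We also allow a \emph{kick}: a fixed constant $F>0$ is added to $X_j'$ for one vertex of stage $m$ during one time interval. An \emph{$\eta$-solution} is a Lipschitz family $X_j\ge-\eta$ with these initial values which satisfies the equation for each $X_j'$ almost everywhere with an error of at most $\eta$.

\subsection{The domains}

The construction has three parameters. We choose $R$ large, then $\Lambda$ large, then $a$ small. Put
\[
L=a^{-1/20},\qquad A=(2L/a)^{1/2}.
\]
In this section and the proof of Lemma \ref{stokes}, $C$ depends only on the network data and $R$, and $C_M$ depends also on a number $M$ introduced below. Constants in $\lesssim$ may depend on $\Lambda$ as well, and $o(1)$ refers to $a\to0$ with everything else fixed. All bounds are uniform in $m$, in the stage, in time and in the kick.

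\step{The skeleton.} Draw stage $n$ in the slab $\{r>0,\ 2<K^nx_3<3\}$. Its links are vertical segments crossing the gap above the slab at radii $RK^{-n}$, $2RK^{-n}$, $3RK^{-n}$, which define their $y_\ell$. By a compactly supported diffeomorphism of the slab, move a short arc of every other edge $\ell$ to a vertical segment at radius $K^{-n}\sqrt{y_\ell}$. These segments and the links are the \emph{necks}. What remains around a vertex is a star. Replace it by a nearby tree of horizontal and vertical segments, with branch points of degree three and vertical terminal segments. Since open cycles do not cross, we can arrange that they use disjoint parts of these trees. All stages $n\ge1$ are drawn as dilates of one another.

\step{The channels.} In the units of its stage, give a neck of length $|\ell|$ the width $a\kappa_\ell|\ell|y_\ell^{-3/2}$. Give the tree of vertex $j$ the width $a\Lambda I_j/\int_{\text{tree}}r^3ds$, and call the result the \emph{chamber} $\mathcal C_j$. Bends, branch points and the joints between chambers and necks are smoothed by pieces whose shape, magnified by $1/a$, does not depend on $a$. For each throttled edge, take an adjoining terminal segment of a chamber of the same stage and insert a \emph{throttle}, that is, a row of equal smooth bulges of the size of the channel width. Inside a chamber all these shapes are fixed relative to its width. The number of bulges is chosen in Lemma \ref{stokes} and is $\lesssim L^2$, so a throttle has length $o(1)$. Therefore
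\begin{equation}\label{mass}
\int_{\mathcal C_j}r^2dx=a\Lambda I_j(1+o(1)).
\end{equation}
Bends, branch points, joints and bulges form the \emph{irregular part}. The rest is the \emph{straight part}.

Let $\Omega_n$ be the solid obtained by rotating stage $n$. Together these solids form a self-similar region $D_*$. Let $D_m\subset D_*$ consist of the stages $0,\dots,m$, with the three joints leading to stage $m+1$ replaced by smooth caps.

\step{The solutions.} Write $h=v_\theta/(Ar)$. Let $v_0$ have $b=0$, and let $h$ equal $X_{j_0}(0)$ on $\mathcal C_{j_0}$ and its joints. Along the adjoining necks $h$ is a smooth function of $x_3$ decreasing to $0$, and elsewhere $h=0$. Then $v_0$ is smooth and satisfies \eqref{slip}. A kick is realized by the azimuthal force which adds $F\mathbf 1_{\mathcal C_j}$ to $\p_\tau h$, in the units of stage $m$.

The domain $D_m$ is smooth and stays away from the axis. So the two dimensional Ladyzhenskaya inequality gives, in the classical way \cite{La2,AS}, a unique global axially symmetric solution $v_m\in C_tH^1\cap L^2_tH^2$ with data $v_0$. Testing with $h^-$ shows that $h\ge0$. From now on $X_j$ denotes the mean of $h$ over $\mathcal C_j$ with respect to $r^2dx$, in the units of its stage.

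For a meridional field let $[b]_n=\|\bS b\|_{L^2(\Omega_n)}$ in the units of stage $n$, and $[b]=\max_n[b]_n$. A \emph{plug flow} is a multiple of $e_3$ in a vertical channel, or of $e_r/r$ in a horizontal one. The following linear facts are proved in Section 4.

\begin{lemma}\label{stokes}
The throttles can be chosen so that each throttled edge $\ell$ has a number $Z_\ell$ and a meridional field $\Phi_\ell\in V$ with the following properties. We have
\[
Z_\ell=(1+o(1))\,\frac{L}{\pi_\ell a^2}\quad(\ell\text{ open}),\qquad Z_\ell=(1+o(1))\,\frac{L^2}{a^2}\quad(\ell\text{ closed}).
\]
The field $\Phi_\ell$ carries unit flux around the cycle of $\ell$ and is a plug flow on the straight part. For distinct open edges the supports are disjoint. Every meridional $b\in V(D_m)$ equals $\sum Q_\ell\Phi_\ell+b_0$, where $b_0$ has zero flux through every cross-section. On each stage, in its units,
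\begin{gather}
Z_\ell^{1/2}|Q_\ell|+a^{-1}\|b_0\|_2+\|\na b\|_2+a^{-1/4}\|b\|_4+(L/a)^{1/2}\|b\|_2\lesssim[b],\label{s1}\\
|\fa(b,\Phi_\ell)-Z_\ell Q_\ell|\lesssim L^{-1/4}Z_\ell^{1/2}[b],\qquad[\Phi_\ell]\lesssim Z_\ell^{1/2},\label{s2}\\
\|\Phi_\ell\|_2^2\approx a^{-1},\qquad\|\Phi_\ell\|_{L^2(\text{\rm irregular})}\lesssim aZ_\ell^{1/2},\qquad|\langle b_0,\Phi_\ell\rangle|\lesssim aZ_\ell^{1/2}\|b_0\|_{L^2(\operatorname{supp}\Phi_\ell)}.\label{s3}
\end{gather}
If $b$ solves the Stokes system in $D_m$ with \eqref{slip}, $b(0)=0$ and meridional force $f_1+f_2$, then
\begin{equation}\label{s4}
[b(t)]\lesssim|\log a|\sup_{s\le t}\max_n\Big((a/L)^{1/2}\|f_1(s)\|_{L^2(\Omega_n)}+a^{1/4}\|f_2(s)\|_{L^{4/3}(\Omega_n)}\Big),
\end{equation}
where each norm is taken in the units of stage $n$.
\end{lemma}

\subsection{The reduction}

The main result of this section is the following.

\begin{proposition}\label{red}
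Fix a network, its initial value and $F$. Suppose that for some $\eta\in(0,1)$ all $\eta$-solutions, for all $m$, all kicks and all intervals $[0,t^*]\subset[0,\tau_0]$, are bounded by one constant. Then $R,\Lambda,a$ can be chosen so that for every $m$ and every kick the following hold on $[0,\tau_0]$.

{\rm(i)} The means $X_j$ of $v_m$ differ by at most $\eta$ from an $\eta$-solution.

{\rm(ii)} In the units of stage $n$, $\|v_m(t)\|_{L^4(\Omega_n)}$ is bounded independently of $m$, $n$, $t$ and the kick.
\end{proposition}

\begin{proof}
In the units of stage $n$ put $\mu_n^4=(a\Lambda)^{-1}\int_{\Omega_n}r^2h^4dx$. This is continuous in time. We assume that
\begin{equation}\label{boot}
\mu_n(t)\le M\qquad\text{for all }n\le m,\ t\le t^*,
\end{equation}
prove (i) and (ii) up to $t^*$, and then show that the inequality is strict. The number $M$, fixed in Step 5, does not depend on $\Lambda$ or $a$.

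\step{Step 1. The size of $b$.}
Apply \eqref{s4} with $f_1=A^2rh^2e_r$ and $f_2=-b\cdot\na b$. By \eqref{boot}, $\|f_1\|_2\lesssim La^{-1/2}$. By \eqref{s1}, $\|f_2\|_{4/3}\lesssim a^{1/4}[b]^2$. Hence
\[
\sup[b]\lesssim|\log a|\,\big(L^{1/2}+a^{1/2}\sup[b]^2\big).
\]
Since $b(0)=0$, continuity in time gives
\begin{equation}\label{bb}
[b]\lesssim L^{1/2}|\log a|.
\end{equation}
With \eqref{s1} and \eqref{boot} this yields (ii). Let $\bar b$ equal $\sum Q_\ell\Phi_\ell$ on the straight part and $0$ on the irregular part. Put $q_\ell=Q_\ell/a$. By \eqref{s1}, \eqref{s3} and \eqref{bb},
\begin{equation}\label{bbar}
\|b-\bar b\|_2\lesssim a^{9/10},\qquad q_\ell=o(1)\quad\text{for closed }\ell.
\end{equation}

\step{Step 2. The open fluxes.}
Let $\ell$ be open, and test the equation for $b$ with $\Phi_\ell$. By \eqref{s3} and \eqref{bbar},
\[
\xi:=\frac{\langle b,\Phi_\ell\rangle}{a\|\Phi_\ell\|_2^2}=q_\ell+o(1).
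\]
By \eqref{s2} the viscous term is $aZ_\ell(q_\ell+o(1))$. The convection term is $\lesssim a^{1/2}[b]^2Z_\ell^{1/2}=o(1)aZ_\ell$. The centrifugal term is $\frac12A^2(H_\ell+o(1))$, where
\[
H_\ell=\int\overline{h^2}\;d(r^2).
\]
This integral runs along the straight horizontal parts of the cycle, the bar is the cross-sectional mean, and the irregular part has been estimated by \eqref{s3}. Since $\frac12A^2=(1+o(1))aZ_\ell\pi_\ell$, we obtain
\begin{equation}\label{loop}
\varepsilon_\ell\,\xi'+\xi=\pi_\ell H_\ell+o(1),\qquad\xi(0)=0,\qquad\varepsilon_\ell=\frac{\|\Phi_\ell\|_2^2}{\Lambda Z_\ell}=o(1).
\end{equation}
All horizontal parts lie in chambers, so $|H_\ell|\le CM^2$ and $|q_\ell|\le C_M$. Consequently $|\bar b|\le C_M/\Lambda$ in the chambers. In the necks $\bar b$ is vertical, and in the links it is $o(1)$.

\step{Step 3. Energy estimates for $h$.}
Cut the channels into cells as long as they are wide. Applying the Poincar\'e, trace and Sobolev inequalities on each cell, and summing the differences of adjacent cell means, we get
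\begin{equation}\label{poin}
\avg_{\mathcal C_j}|g-\bar g|^2+\avg_\Sigma|g-\bar g|^2\le\frac C{a\Lambda}\int|\na g|^2,\qquad
\|g\|_{L^4(\Omega_n)}^2\lesssim a^{-1/2}\|g\|_{H^1(\Omega_n)}^2 .
\end{equation}
Here $\bar g$ is the mean over $\mathcal C_j$, $\Sigma$ is the end section of an adjoining neck, and the integral is over the chamber and its joints. (The constant for a joint depends on $\Lambda$, but it is less than $1/(a\Lambda)$ for small $a$.)

Fix $n$ and use its units. Let $\varphi=K^{-20|n'-n|}$ on stage $n'$, except on the links, where $\varphi$ interpolates linearly in $x_3$. For $\nu=2,4$ put
\[
\mathcal E_\nu=\frac1{a\Lambda}\int\varphi r^2h^\nu,\qquad\mathcal D_\nu=\frac1a\int\varphi r^2|\na h^{\nu/2}|^2.
\]
Changing units from $n'$ to $n$ costs at most $K^{5|n'-n|}$ in every term below. So all sums over stages converge, and $\mathcal E_\nu\le C_M$. Testing the second equation of \eqref{asns} with $\varphi h^{\nu-1}$ gives
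\[
\mathcal E_\nu'+2\mathcal D_\nu\le\frac1a\int\Big(-r^2\na\varphi\cdot\na h^\nu+r^2h^\nu\,b\cdot\na\varphi-2(\nu-1)\varphi\,r\,v_rh^\nu\Big)+C_M,
\]
where $C_M$ accounts for the kick. Since $\varphi$ is linear on each link, the first term reduces to means of $h^\nu$ over the ends of the links. By \eqref{poin} it is at most $C_M+C\mathcal D_\nu/\Lambda$. In the other two terms, $\bar b$ contributes at most $(C_M+o(1))\mathcal E_\nu$ by Step 2. By \eqref{bbar} and \eqref{poin}, $b-\bar b$ contributes $\lesssim a^{2/5}(\mathcal E_\nu+\mathcal D_\nu)$. Therefore
\begin{equation}\label{en}
\mathcal E_\nu'+\mathcal D_\nu\le C_M,\qquad\int_I\mathcal D_\nu\,d\tau\le C_M\quad\text{if }|I|\le1.
\end{equation}

\step{Step 4. The equations for the means.}
Write \eqref{ode}, including the kick, as $X_j'=\mathcal F_j(X)$, and put
\[
\mathcal R_j(\tau)=X_j(\tau)-X_j(0)-\int_0^\tau\mathcal F_j(X).
\]
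Given $\eta'>0$, we claim that the oscillation of $\mathcal R_j$ on slow time intervals of length at most $1$ is at most $\eta'$, provided $\Lambda$ is large and then $a$ is small.

If not, there is a sequence of counterexamples with $\Lambda\to\infty$, and with $a\to0$ so fast that all $o(1)$ terms tend to zero. Shift the intervals to start at $0$. We may assume that their lengths converge and that $j$ always has the same position in the same type of stage.

On a neck $\ell:i\to j$, let $s\in[0,|\ell|]$ be arclength, let $\Theta(s,\tau)$ be the cross-sectional mean of $h$, and let $aq$ be the flux of $b$. By \eqref{bbar}, the flux of $a^{-1}r^2(hb-\na h)$ through the section at $s$ is
\begin{equation}\label{J}
J(s,\tau)=y_\ell\,q\,\Theta-\kappa_\ell|\ell|\,\p_s\Theta+o(1)\qquad\text{in }L^2_\tau L^1_s.
\end{equation}
By \eqref{poin} and \eqref{en}, $\Theta$ is bounded in $L^2_\tau H^1_s$, and its end values differ from $X_i$ and $X_j$ by at most $C_M\Lambda^{-1/2}$ in $L^2_\tau$.

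Let $\varphi_j$ equal $1$ on $\mathcal C_j$ and its joints, and decrease linearly to $0$ along the adjoining necks. By \eqref{mass}, \eqref{boot} and H\"older's inequality,
\[
Y_j:=\frac1{a\Lambda}\int\varphi_jr^2h\quad\text{satisfies}\quad|Y_j-I_jX_j|\le C_M\Lambda^{-3/4}+o(1).
\]
Apart from the kick, $Y_j'$ is the signed sum of the $s$-averages of $J$ over the adjoining necks. It is thus bounded in $L^2_\tau$. Along a subsequence, the means in this stage and its neighbors therefore converge uniformly.

By \eqref{poin} and \eqref{en}, $H_\ell$ converges in $L^1_\tau$ to the sum in \eqref{flux}, evaluated at the limit. It is also bounded. So \eqref{loop} and \eqref{bbar} show that the flux $q$ of each neck converges strongly in $L^2_\tau$ to its value in the network system. We may now pass to the weak limit in \eqref{J}. Inside the neck, the equation for $h$ says that $\p_sJ$ is $\Lambda^{-1}$ times the $\tau$-derivative of a sequence bounded in $L^2$. Hence the limit $J$ does not depend on $s$. Solving
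\[
y_\ell q\Theta-\kappa_\ell|\ell|\,\p_s\Theta=J,\qquad\Theta(0)=X_i,\quad\Theta(|\ell|)=X_j
\]
gives exactly $J=J_\ell$. So the limit solves \eqref{ode}, a contradiction. The claim is proved.

Now put $\zeta_j(\tau)=\int_0^\tau e^{s-\tau}d\mathcal R_j(s)$. Then $|\zeta_j|\le4\eta'$ and $(X_j-\zeta_j)'=\mathcal F_j(X)+\zeta_j$. The means lie in $[0,C_M]$ and $\mathcal F_j$ is locally Lipschitz. So $X-\zeta$ is an $\eta$-solution if $\eta'$ is small. This is (i).

\step{Step 5. Closing the argument.}
By (i) and the hypothesis, the $X_j$ are bounded independently of $M$. Apply \eqref{poin} to $h$ and to $h^2$, and integrate along the necks. This gives, for each stage,
\[
\mu_n^4\le C\sum_{j\in\text{stage }n}X_j^4+\frac{C_M}\Lambda(1+\mathcal D_2+\mathcal D_4).
\]
We sum over stages with the weights $\varphi$ and use \eqref{en}. The average of $\mathcal E_4$ over a slow time interval of length $\vartheta\le1$ is then at most $C_1+C_M/(\vartheta\Lambda)$, where $C_1$ is independent of $M$, $\Lambda$ and $a$. We may also assume $\mathcal E_4(0)\le C_1$. Since $\mathcal E_4'\le C_M$,
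\[
K^{-20}\mu_n^4\le\mathcal E_4\le C_1+C_M\vartheta+C_M/(\vartheta\Lambda)\qquad\text{on }[0,t^*].
\]
Take $M^4=2K^{20}(C_1+1)$, then $\vartheta$ small, then $\Lambda$ large, then $a$ small. Then \eqref{boot} is strict, so it holds up to $\tau_0$.
\end{proof}

\section{Proof of the main result}

\subsection{The network and its a priori bounds}

Fix an integer $d\ge4$ with $1/(d-1)<\epsilon$, and let $B=10^{3d+4}$. For $K$ large, depending on $d$, put
\[
\sigma=(4K^2B)^{1/(d-1)},\quad\gamma=\frac1{8\sigma K^2B},\quad\rho=\frac1{8\sigma KB^2},\quad c=\rho^{3/5},\quad\delta=K^{-10}.
\]
Let $s_k=\sigma^k/4$ for $0\le k<d$, and $s_d=s_{d-1}=K^2B$. As $K\to\infty$,
\begin{equation}\label{par}
\rho K^2=\text{const}\cdot K^{1-2/(d-1)},\qquad c^2\ll\rho,\qquad\rho B\ll c^{3/2},\qquad\delta\ll c^3K^{-2}.
\end{equation}
Finally $\eta$ is chosen small, depending on $d$ and $K$. Constants in $O(\cdot)$ depend only on $d$ and $K$.

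A stage $n\ge1$ has the following vertices and inertias:
\[
\begin{array}{c|cccccc}
\text{vertex}&g&z&u&f_0&f_k\ (1\le k\le d)&w,\ e\\ \hline
\text{inertia}&1&1&\delta&8\delta&\delta\gamma/s_k&\eta\delta
\end{array}
\]
Here $g$ is a brake, $z$ is the store and $u$ is the pump. The $f_k$ raise the angular velocity by moving the fluid towards the axis, and $w,e$ carry the outward signal. The edges are as follows.
\begin{itemize}
\item An open cycle $g\to z\to u\to f_0\to\dots\to f_d\to g$, with $\pi=1$. Its edges have, in order, $y=1-c^2/8,\ 1,\ 2,\ \gamma/s_0,\dots,\gamma/s_d$.
\item An open cycle $e\to z\to w\to e$, with $\pi=\eta$ and $y=1,1,2$. In both cycles every edge has $\kappa=\eta^2$, the last edge is throttled, and the others belong to the tree.
\item Closed edges, with $y=1$: $ug$ with $\kappa=c$; $f_0g$ with $\kappa=32$; $f_kg$ with $\kappa=4\gamma/s_k$ for $1\le k\le d$; and $we$ with $\kappa=\eta K^{-2}$.
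\item Links from the preceding stage: $g_-g$ with $\kappa=\eta^{-2}$, which belongs to the tree; $f_{d,-}z$ with $\kappa=\rho$; and $w_-e$ with $\kappa=10^4\eta$.
\end{itemize}
The subscripts $\mp$ refer to the stages $n\mp1$. Stage $0$ is a path with three vertices $g,f_d,w$ of inertia $\eta^{-4}$, and with $y=\kappa=1$. Its vertex $f_d$ is $j_0$, with initial value $4K^2$. The kick acts on $w$, with $F=1/\delta$.

To draw the graph, put $g$ on the left, the path $z,u,f_0,\dots,f_d$ down the middle, and $e$ above $w$ on the right. There are no crossings. The two open cycles meet only at $z$, where the cyclic order of the neighbors is $f_{d,-},g,u,w,e$. So Definition \ref{net} is satisfied.

We denote each unknown by the name of its vertex, except that $X_{f_k}=s_kf_k$. Put $p=Bf_{d,-}$ and $\tilde q=w^2-e^2$, and let $q$ be the flux of the first cycle. In Lemmas \ref{box}--\ref{back} we consider an arbitrary $\eta^3$-solution.

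\begin{lemma}\label{box}
The unknowns of stage $0$ stay within $\eta$ of their initial values. In every other stage,
\begin{equation}\label{bx}
g\le\eta,\qquad z,w\le2,\qquad u,f_k\le1,\qquad e\le10^{-2},\qquad q\ge-\eta.
\end{equation}
Up to errors $O(\eta)$, we have $f_k\le u$ for $k<d$,
\begin{equation}\label{q}
c^2z^2/8+u^2/2\le q\le c^2z^2/8+u^2,
\end{equation}
and
\begin{equation}\label{sys}
\begin{aligned}
z'&=-qz+\rho(p-z),\\
\delta u'&=q(z-2u)-cu,\\
\delta f_0'&=q(u-\gamma f_0/2)-4f_0,\\
\delta f_k'&=q(f_{k-1}-f_k)-4f_k\qquad(1\le k<d),\\
\delta f_d'&=q(f_{d-1}-f_d)-4f_d-\{f_d-z_+/B\},\\
\delta w'&=\tilde q^+(z-2w)+\tilde q^-(2e-w)-K^{-2}(w-e)+\{10^4K^{-1}(e_+-K^{-2}w)\}+\chi,\\
\delta e'&=\tilde q^+(2w-e)+\tilde q^-(z-2e)+K^{-2}(w-e)-10^4(e-K^{-2}w_-).
\end{aligned}
\end{equation}
The terms in braces are absent in stage $m$. We have $\chi=1$ in stage $m$ during the kick, and $\chi=0$ otherwise. If there is no kick, then $w\le K^{-2}/10$ in every stage.
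\end{lemma}

\begin{proof}
Consider the maximal interval on which the bound for stage $0$ and \eqref{bx} hold. We show that they are strict there. In stage $0$ we have $X_j'=O(\eta^2)$, which suffices. In the other stages, substitution into \eqref{ode} gives \eqref{sys}; for $f_d$ one uses $\rho/(K\gamma)=1/B$. Formula \eqref{flux} gives
\[
q=c^2z^2/8+u^2-\sum_{k<d}\lambda_kf_k^2+O(\eta^2),\qquad\lambda_0=\frac{2-4\gamma}{16},\quad\lambda_k=\gamma(\sigma-1)s_k\ \ (k\ge1),
\]
and $\sum\lambda_k\le\frac18+\gamma\sigma s_{d-1}=\frac14$. In particular $q\le1.1$. As $3q+c<4$, \eqref{sys} implies
\[
\delta(f_0-u)'\le-4(f_0-u)+O(\eta),\qquad\delta(f_k-u)'\le q(f_{k-1}-u)-(q+4)(f_k-u)+O(\eta)
\]
for $1\le k<d$. So $f_k\le u+O(\eta)$ for $k<d$. This proves \eqref{q} with error $O(\eta^2)$, and hence $q>-\eta$.

Suppose $z\ge3/2$. If $u\le1/20$, then
\[
\delta u'\ge1.4\,(9c^2/32+u^2/2)-cu-O(\eta)\ge c^2/40.
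\]
If $1/20\le u\le1/2$, then $\delta u'\ge u^2/4-cu-O(\eta)\ge c^2/40$ too. So once $z$ has been at least $3/2$ for a time $21\delta/c^2$, we have $u\ge1/2$, and then $z'<0$. Since always $z'\le2\rho B$, it follows that $z\le1.6$. Then $u'<0$ at $u=0.9$, so $u\le0.9$, and $f_k<1$ for $k<d$.

By \eqref{sys}, $f_d'<0$ at $f_d=1$, $\delta w'<-6$ at $w=2$, and $\delta e'<-80$ at $e=10^{-2}$. At $g=\eta$ we have $g'\le O(1)-\eta^{-1}(1-K^{-2}-K^{-1})<0$. So \eqref{bx} is strict.

Without a kick, the bounds $w\le K^{-2}/10$ and $e\le K^{-4}/5$ persist in all stages. Indeed, while they hold, equality in the first gives $\delta w'\le(0.02-0.1)K^{-4}+10^4K^{-5}<0$. Equality in the second gives $\delta e'\le K^{-4}-10^3K^{-4}<0$.
\end{proof}

By this lemma, Proposition \ref{red} applies with $\eta^3$ in place of $\eta$. This fixes $D_*$ and $v_0$, and we set $T_1=\tau_0$.

\subsection{The inward cascade and the outward signal}

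We say that a stage is \emph{at rest} if $z\le1/2$ and $u\le c/2$. We call $[\tau,\tau+\frac14]$, in its slow time, a \emph{pulse} if
\[
u\le20c\ \text{ on }[\tau-1,\tau],\qquad z\ge0.7\ \text{ on }[\tau,\tau+\tfrac14],\qquad Bf_d\ge3\ \text{ on }[\tau+K^{-2},\tau+\tfrac14].
\]
Put $N=\lfloor\rho K^2/30\rfloor$. In this subsection we use \eqref{par} freely, and absorb the $O(\eta)$ errors into the constants.

\begin{lemma}\label{fire}
Suppose a stage is at rest at the start of a slow time interval of length $K^2/5$ on which $p\ge3$. Then this interval contains $N$ pulses, whose starting points are at least $1$ apart.
\end{lemma}

\begin{proof}
We show that within a time $5/\rho$ the stage has a pulse and returns to rest. First note that $q(z-2u)\le c^2z^3/8+u\min(uz,z^2/8)+O(\eta)$. Hence
\begin{equation}\label{reset}
\delta u'\le2c^3-cu/2\qquad\text{if }z\le2\sqrt c,\quad\text{or if }z\le9\sqrt c\text{ and }u\le\sqrt c/20.
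\end{equation}

\step{Charging.} While $u\le20c$ we have $qz\le10^3c^2$, so $\rho/2\le z'\le2\rho B$. At $u=c/2$ and $z\le1$ we have $\delta u'\le3c^2/8-c^2/2+O(\eta)<0$. So $u$ first reaches $20c$ at a time $\tau$ with $z(\tau)\ge1$. This takes at least $1/(4\rho B)\ge1$ and, since $z\le2$, at most $4/\rho+O(\eta)$.

\step{Firing.} Since $q\le1.1$, we have $z\ge0.7$ on $[\tau,\tau+\frac14]$. For $20c\le u\le1/4$ this gives $\delta u'\ge u^2/10-cu-O(\eta)\ge10c^2$. So after a time $\delta/c^2$, and until $\tau+\frac14$, we have $u\ge1/4$ and $q\ge1/33$. Then
\[
\delta f_0'\ge1/140-5f_0,\qquad\delta f_k'\ge f_{k-1}/33-7f_k-O(\eta)\quad(1\le k\le d).
\]
After a further time $(d+1)\delta$ we get $f_k\ge10^{-3(k+1)}$ for all $k$, and so $Bf_d\ge3$. Thus $[\tau,\tau+\frac14]$ is a pulse.

\step{Discharging.} At its end $u\ge z/8$. This persists while $z\ge8\sqrt c$, because at $u=z/8$
\[
\delta u'\ge u(3z^2/64-c)-O(\eta)\ge c^{3/2}>\delta z'.
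\]
Meanwhile $z'\le-z^3/128+2\rho B\le-z^3/256$. So $z$ reaches $8\sqrt c$ within a time $2/c$. During the next $10^4/c$ units of time, $z\le9\sqrt c$.

If $u\le\sqrt c/20$ at some moment in the first half of this period, then \eqref{reset} applies from that moment on. Otherwise $z'\le-cz/800+2\rho B$ throughout the first half. Then $z\le\sqrt c$ at its end, and \eqref{reset} applies throughout the second half. In both cases the stage is at rest when the period ends.
\end{proof}

\begin{lemma}\label{next}
If $1\le n<m$, every pulse of stage $n$ contains $N$ pulses of stage $n+1$, with starting points at least $\tau_{n+1}$ apart in the time $t$.
\end{lemma}

\begin{proof}
Use the slow time of stage $n+1$, with the given pulse starting at $0$, and let $z,u,p$ refer to stage $n+1$. On $[-K^2,0]$, stage $n$ has $q\le401c^2$ and $f_{d-1}\le21c$. So its equation for $f_d$ gives $\delta K^2p'\le c-5p+z$. The function $\hat z=z+\rho\delta K^2p/5$ therefore satisfies
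\[
\hat z'\le\rho(c-4z)/5+O(\eta)\le\rho(c-\hat z)/2.
\]
By \eqref{par}, $z(0)\le2c$. Hence $z\le\sqrt c$ on $[0,1]$, and by \eqref{reset} the stage is at rest at time $1$. Since $p\ge3$ on $[1,K^2/4]$, Lemma \ref{fire} applies.
\end{proof}

The next lemma shows that a kick in the last stage reaches every stage, provided all the stores are charged. Subscripts now indicate the stage.

\begin{lemma}\label{back}
Let $T\le\tau_0/5$. Suppose $z_n(T)\ge0.6$ for $1\le n\le m$, and the kick acts during $[T,T+\tau_m]$. Then $w_n\ge1/8$ on $[T+\tau_n/20,\,T+\tau_n/10]$ for $1\le n\le m$.
\end{lemma}

\begin{proof}
Since $z'\ge-1.2z-O(\eta)$, we have $z_n\ge1/2$ on $[T,T+\tau_n/10]$. On this interval, as long as $w_n\le1/4$, the first two terms in the equation for $w_n$ are at least $-O(\eta)$. At $w_n=1/8$ we have $\tilde q\ge1/65$, and so $w_n'>0$. It therefore suffices to show that $w_n$ reaches $1/8$ by the time $T+\tau_n/20$.

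For $n=m$ this holds because the kick gives $\delta w_m'\ge1/2$ while $w_m\le1/4$. Suppose the conclusion holds for $n+1$. On the corresponding interval,
\[
\delta e_{n+1}'\ge0.24/65-(10^4+1)e_{n+1}-O(\eta).
\]
Thus $10^4e_{n+1}\ge1/400$ on $[T+\tau_{n+1}/15,\,T+\tau_{n+1}/10]$. There $\delta w_n'\ge1/(500K)$ while $w_n\le1/4$. In the slow time of stage $n$ this interval has length $K^{-2}/30\gg K\delta$, so $w_n$ reaches $1/8$ within it.
\end{proof}

\subsection{Completion of the proof}

\step{Limits as $m\to\infty$.} Take any sequence $v_m$, with or without kicks, extended by zero to $D_*$. The force of a kick is supported in $\Omega_m$ and is $O(K^{-m/2})$ in $L^1_tL^2$. By the energy identity and Lemma \ref{ineq}, $v_m$ is bounded in $L^\infty_tL^2\cap L^2_tH^1(D_m)$.

Each $v_m(t)$ is orthogonal to gradients, so it lies in the $L^2$ closure of $V(D_*)$. If $\phi\in V(D_*)$ vanishes near the origin, the functions $\langle v_m(t),\phi\rangle$ are equicontinuous for large $m$. Such $\phi$ are dense, by Lemma \ref{ineq}. Hence a subsequence converges weakly in $L^2$, uniformly on $[0,T_1]$. By Rellich's theorem it converges strongly in $L^2(D_k\times(0,T_1))$ for each $k$. The limit $v$ is an axially symmetric weak solution in $L^\infty_tL^2\cap L^2_tV(D_*)$, with data $v_0$ and no force. Its chamber means are the uniform limits of those of $v_m$.

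The bound in Proposition \ref{red}(ii) passes to the limit. It gives $\int_{\Omega_n}|v|^2\le CK^{-n}$, which is the scaled energy bound. With the Sobolev inequality on one stage it also gives
\[
\int_{\Omega_n}|v|^4\le C\int_{\Omega_n}\big(|\na v|^2+|v|^2/r^2\big).
\]
By Lemma \ref{ineq}, $v\in L^4(D_*\times(0,T_1))$. So $\p_tv\in L^2_tV'$, which implies continuity in $L^2$ and the energy equality. Thus every such limit is a Leray--Hopf solution satisfying (d).

\step{The singular times.} From now on $v_m$ is the solution without a kick, and $v$ is a limit of these. Stage $1$ is at rest at time $0$ and has $p=4+O(\eta)$. Lemmas \ref{fire} and \ref{next} give nested families of pulses in $[0,\tau_0/5]$, with $N^n$ pulses of stage $n$ for each $n\le m$. Let $\omega_m$ be normalized Lebesgue measure on the union of the pulses of stage $m$. An interval of length at most $\tau_n$ meets at most two of the pulses of stage $n$, so its measure is at most $2N^{-n}$.

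Pass to a subsequence such that $\omega_m$ converges weakly to a probability measure, and let $E$ be its support. The limit obeys the same bound on open intervals. By the mass distribution principle and \eqref{par},
\[
\dim_HE\ge\frac{\log N}{2\log K}\longrightarrow\frac12-\frac1{d-1}\qquad(K\to\infty).
\]
So $\dim_HE>\frac12-\epsilon$ if $K$ was chosen large.

Let $T\in E$, and choose $t_m\in\operatorname{supp}\omega_m$ with $t_m\to T$. The means of $v_m$ satisfy $X_{z_n}(t_m)\ge0.7-\eta^3$ for $1\le n\le m$. So the means of $v$, which are continuous, exceed $0.6$ on an interval around $T$, for each $n$. On that interval $\|v(t)\|_{L^\infty(\Omega_n)}\ge C^{-1}K^n$. This proves the unboundedness in (b). Lemma \ref{local} now gives (a), with $T_*\le\min E$.

\step{The branches.} With $T$ and $t_m$ as above, let $v_m^T$ be the solution in $D_m$ with a kick during $[t_m,t_m+\tau_m]$, and let $v^T$ be a limit along a further subsequence. Since $v_m^T=v_m$ up to $t_m$, we have $v^T=v$ on $[0,T]$. The $\eta^3$-solution associated with $v_m^T$ has $z_n(t_m)\ge0.7-2\eta^3$. Lemmas \ref{back} and \ref{box} give, for every $n\ge1$, at the time $T+\tau_n/10$,
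\[
X_{w_n}[v^T]\ge\tfrac18-\eta^3>\tfrac1{10}K^{-2}+\eta^3\ge X_{w_n}[v].
\]
So $v^T$ leaves $v$ exactly at time $T$, and different times in $E$ give different solutions. This proves (c) and the theorem. \qed

\section{Linear estimates and strong solutions in the network domain}

This section contains the proof of Lemma \ref{stokes} and the two lemmas used in Section 3.3.

\begin{proof}[Proof of Lemma \ref{stokes}]
\emph{Step 1. Estimates on cells.}
Write $b=r^{-1}\na^\perp\psi$ in the meridian section. The stream function is constant on each boundary component. If the fluxes through the throttled edges vanish, then all fluxes vanish, since the remaining edges form a tree. So a field $b_0$ with zero fluxes has a stream function $\psi_0$ vanishing on the whole boundary.

Cut the section into cells of diameter $\approx a$, each containing a straight piece of channel. Magnified by $1/a$, they have finitely many shapes, up to bounded changes in the lengths of the straight pieces. A planar rigid motion tangent to a straight wall is a translation along it. It vanishes if its flux is zero, or if it is also tangent to a bulge. Korn's inequality and compactness therefore give, on each cell,
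\begin{equation}\label{cell}
a^{-2}\|\psi_0\|_2+a^{-1}\|b_0\|_2+a^{-1/2}\|b_0\|_4+\|\na b_0\|_2\lesssim\|\bS b_0\|_2 .
\end{equation}
(The weight $r$ in the flux varies by $O(a)$ on a cell, and this error is absorbed.) On a cell containing a bulge, the bounds for the velocity in \eqref{cell} hold for every tangent field $b$, and its flux is $\lesssim a\|\bS b\|_2$.

\step{Step 2. The throttles and the fields $\Phi_\ell$.}
On any cell, unit flux can be carried between two openings by a \emph{standard field}. By this we mean one that matches the plug flows there and whose stream function has $k$-th derivatives $\lesssim a^{-k}$. Its dissipation is $\lesssim a^{-2}$.

For a throttle with $\nu$ bulges, let $Z(\nu)$ be the minimum of $2\int|\bS\phi|^2$ over the divergence free meridional fields on it which are tangent to the walls and have unit flux. No condition is imposed at the ends. By Step 1, $Z(\nu)\approx\nu a^{-2}$. The minimizer $\phi$ is orthogonal, in this quadratic form, to all fields of zero flux.

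Among the first $\lceil\sqrt\nu\rceil$ cells there is one on which $\phi$ has dissipation $\lesssim\sqrt\nu a^{-2}$. Replace $\phi$ by standard fields before this cell, and interpolate the stream functions within it. Do the same at the other end. The new field $\tilde\phi$ has dissipation at most $Z(\nu)+O(\sqrt\nu a^{-2})$. By orthogonality,
\[
\|\bS(\tilde\phi-\phi)\|_2^2\lesssim\sqrt\nu\,a^{-2}.
\]
Adding one cell with a standard field shows that $0\le Z(\nu+1)-Z(\nu)\lesssim\sqrt\nu a^{-2}$. So we can choose $\nu$, with $L\lesssim\nu\lesssim L^2$, such that $Z_\ell=Z(\nu)$ has the stated size.

Let $\Phi_\ell$ equal $\tilde\phi$ on the throttle of $\ell$, a plug flow on the straight part of its cycle, and a standard field on the boundedly many remaining cells of the cycle. It vanishes on all other throttles, and its dissipation outside its own throttle is $\lesssim a^{-2}$. Hence, for $\ell'\ne\ell$,
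\begin{equation}\label{orth}
\begin{gathered}
\fa(\Phi_\ell,\Phi_\ell)=Z_\ell(1+O(L^{-1/2})),\qquad|\fa(\Phi_\ell,\Phi_{\ell'})|\lesssim a^{-2},\\
|\fa(\Phi_\ell,b_0)|\lesssim L^{-1/4}Z_\ell^{1/2}\|\bS b_0\|_{L^2(\operatorname{supp}\Phi_\ell)}.
\end{gathered}
\end{equation}
By the definition of $Z_\ell$ we have $Z_\ell Q_\ell^2\le2[b]^2$, and so $[b_0]\lesssim[b]$. Step 1 gives the first two bounds in \eqref{s3}, as well as $\|\na\Phi_\ell\|_2\lesssim Z_\ell^{1/2}$ and $\|\Phi_\ell\|_4\lesssim a^{-3/4}+a^{1/2}Z_\ell^{1/2}$. On a straight channel a plug flow is orthogonal in $L^2$ to every field of zero flux, which gives the last bound in \eqref{s3}. Now \eqref{s1} and \eqref{s2} follow. They are local: only the stages within distance two enter $[b]$.

\step{Step 3. A weighted resolvent estimate.}
We adapt the method of Combes and Thomas \cite{CT}. Let $\alpha_n>0$ be weights with $K^{-20}\le\alpha_{n+1}/\alpha_n\le K^{20}$. Let $\alpha$ equal $\alpha_n$ on stage $n$, except on the links, where it interpolates smoothly in $x_3$. Write $\alpha_\ell=\alpha_n$ for edges of stage $n$, and define
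\[
\mathcal Tb=\sum\alpha_\ell Q_\ell\Phi_\ell+r^{-1}\na^\perp(\alpha\psi_0)\in V.
\]
Divide the throttled edges of each stage into two groups, the links and the rest. For complex $b$, with all quantities in one common system of units, put
\[
\mathcal V_\alpha(b)=\sum\alpha_\ell Z_\ell|Q_\ell|^2+2\int\alpha|\bS b_0|^2,\qquad
\mathcal H_\alpha(b)=\sum_{\text{groups }G}\alpha_G\Big\|\sum_{\ell\in G}Q_\ell\Phi_\ell\Big\|_2^2+\int\alpha|b_0|^2 .
\]
By \eqref{cell}, the terms with derivatives of $\alpha$ have relative size $O(a)$ in both forms. So \eqref{orth} gives $\fa(b,\mathcal Tb)=(1+o(1))\mathcal V_\alpha(b)$.

In $\langle b,\mathcal Tb\rangle$, the products of the $\Phi_\ell$ with fields of zero flux are $o(1)\mathcal H_\alpha(b)$ by \eqref{s3}. It remains to treat products from different groups. In local units, a unit plug flow in a neck has squared norm $(1+o(1))y_\ell/(a\kappa_\ell)$. Only $\Phi_\ell$ passes through the neck $\ell$. Thus
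\[
\Big\|\sum_{\ell\in G}Q_\ell\Phi_\ell\Big\|_2^2\ge\sum_{\ell\in G}\frac{y_\ell|Q_\ell|^2}{2a\kappa_\ell},\qquad\text{with }y_\ell\ge R^2\text{ for links.}
\]
If cycles from different groups overlap, then one of the groups consists of links, and the overlap contains no link. So $|\langle\Phi_\ell,\Phi_{\ell'}\rangle|\le(C_0+C/\Lambda+o(1))/a$, where $C_0$ does not depend on $R$. These products have relative size $O(1/R)$. Choosing $R$, $\Lambda$ and $a$ in turn, we get $|\langle b,\mathcal Tb\rangle-\mathcal H_\alpha(b)|\le\frac14\mathcal H_\alpha(b)$. Therefore
\begin{equation}\label{coer}
|\lambda|\mathcal H_\alpha(b)+\mathcal V_\alpha(b)\le4\,|\lambda\langle b,\mathcal Tb\rangle+\fa(b,\mathcal Tb)|\qquad\text{for }|\arg\lambda|\le2\pi/3.
\end{equation}

\step{Step 4. The semigroup.}
Let $\mathcal A$ be the positive self-adjoint Stokes operator defined by $\fa$ on meridional fields. We omit the Leray projection from the notation. Let $f$ be supported in $\Omega_k$, use the units of stage $k$, and take $\alpha_n=K^{10|n-k|}$. Let $|f|$ denote either $(a/L)^{1/2}\|f\|_2$ or $a^{1/4}\|f\|_{4/3}$, and put $b_\lambda=(\lambda+\mathcal A)^{-1}f$.

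The right side of \eqref{coer} is then $4|\langle f,\mathcal Tb_\lambda\rangle|$. We estimate it by \eqref{s1}, or by the inequality $\|\phi\|_4^2\lesssim\|\phi\|_2(\|\na\phi\|_2+a^{-1}\|\phi\|_2)$, which holds cell by cell. This gives
\[
\mathcal V_\alpha(b_\lambda)^{1/2}\lesssim|f|\min(1,a^{-C}|\lambda|^{-1/4}).
\]
Let $b^s=\mathcal A^{-1}f$. By \eqref{s1} on each stage, and \eqref{coer} with the weights $\alpha_n^2$, we have $\mathcal H_\alpha(b^s)\lesssim\mathcal V_{\alpha^2}(b^s)\lesssim|f|^2$. Since $b_\lambda-b^s=-\lambda(\lambda+\mathcal A)^{-1}b^s$, another use of \eqref{coer} gives
\[
\mathcal V_\alpha(b_\lambda-b^s)^{1/2}\lesssim|\lambda|^{1/2}|f|.
\]
Now $e^{-t\mathcal A}f=\frac1{2\pi i}\int e^{\lambda t}b_\lambda\,d\lambda$ over the rays $\arg\lambda=\pm2\pi/3$, and $b_\lambda$ may be replaced by $b_\lambda-b^s$ in this integral. Hence
\[
\mathcal V_\alpha(e^{-t\mathcal A}f)^{1/2}\lesssim|f|\,t^{-1}\min(1,\ a^{-C}t^{1/4},\ t^{-1/2}).
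\]
The integral of the right side over $t>0$ is $\lesssim|\log a|\,|f|$. Also $[b]_n\lesssim K^{-4|n-k|}\mathcal V_\alpha(b)^{1/2}$, since the change of units costs at most $K^{|n-k|/2}$. Duhamel's formula and summation over $k$ give \eqref{s4}.
\end{proof}

From here on the domain is fixed, and constants may depend on it.

\begin{lemma}\label{ineq}
In $D_*$, and in $D_m$ uniformly in $m$, all fields $v$ and functions $g$ for which the right sides are finite satisfy
\[
\|\na v\|_2+\|v/r\|_2+\|v\|_6\le C(\|\bS v\|_2+\|v\|_2),\qquad\|g\|_2\le C(\|r\na g\|_2+\|rg\|_2).
\]
The fields vanishing near the origin are dense in $V(D_*)$.
\end{lemma}

\begin{proof}
Let $U_n$ be the union of stages $n$ and $n+1$. Up to dilation by $K^{-n}$, these are finitely many connected Lipschitz domains, and $r\approx K^{-n}$ on $U_n$. By Korn's inequality there are matrices $M_n$ with $\|\na v-M_n\|_{L^2(U_n)}\le C\|\bS v\|_{L^2(U_n)}$. Comparing on the overlaps, the numbers $\beta_n=K^{-3n/2}|M_n|$ satisfy
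\[
\beta_{n+1}\le K^{-3/2}\beta_n+C\|\bS v\|_{L^2(U_n\cup U_{n+1})}.
\]
Summing the squares bounds $\|\na v\|_2$. The same argument with Poincar\'e's inequality, applied to $K^{-n/2}|\avg_{U_n}v|$ and $K^{-3n/2}|\avg_{U_n}g|$, gives the two Hardy inequalities. The bound for $\|v\|_6$ follows by summing the Sobolev inequalities on the $U_n$.

For density, let $\chi_n(x_3)$ pass from $1$ to $0$ along the links of stage $n+1$. If $v\in V$, then $v\cdot\na\chi_n$ has integral zero. So it is the divergence of a field in $H^1_0(U_n)$ with norm at most $C\|v/r\|_{L^2(U_n)}$, by Bogovskii's theorem. Subtract this field from $\chi_nv$ and let $n\to\infty$.
\end{proof}

By density, \eqref{coer} with $\lambda=0$ holds in $D_*$ for bounded weights. Truncating the weights of Step 4, we see that the solution $b\in V(D_*)$ of the steady Stokes system with a meridional force $f\in L^{3/2}(D_*)$ satisfies
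\begin{equation}\label{steady}
[b]_n\le C\sum_kK^{-4|n-k|}\|f\|_{L^{4/3}(\Omega_k)},
\end{equation}
with each norm in the units of its stage.

\begin{lemma}\label{local}
Let $v$ be one of the limits constructed in Section 3.3. There is $T_*\in(0,T_1]$ such that $v$ is bounded on $D_*\times[0,t]$ for every $t<T_*$, and every Leray--Hopf solution with data $v_0$ equals $v$ on $[0,T_*]$. If $T_*<T_1$, then $v$ is unbounded on $D_*\times[0,T_*)$.
\end{lemma}

\begin{proof}
\emph{Step 1. Strong solutions.}
We follow \cite{La2}. Suppose that a datum $\tilde v_0\in V$ satisfies
\begin{equation}\label{comp}
|\fa(\tilde v_0,\phi)+\langle\tilde v_0\cdot\na\tilde v_0,\phi\rangle|\le C\|\phi\|_2\qquad(\phi\in V),
\end{equation}
as $v_0$ does. Take Galerkin approximations $\tilde v$ whose first basis element is $\tilde v_0$, and put $Y=\|\p_t\tilde v\|_2^2$. Then $Y(0)$ is bounded. The energy identity, the differentiated equation and Lemma \ref{ineq} give
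\[
\|\tilde v\|_{H^1}^2\le C(1+Y^{1/2}),\qquad Y'\le C(1+\|\tilde v\|_{H^1}^4)Y.
\]
So for a short time there is a solution in $L^\infty_tH^1$ with $\p_t\tilde v\in L^\infty_tL^2$. Serrin's weak--strong uniqueness argument uses only Lemma \ref{ineq}, and shows that such a solution is unique among Leray--Hopf solutions.

Let $T_*$ be the supremum of the times $t$ with $\p_tv\in L^\infty(0,t;L^2)$. Then $T_*>0$, and uniqueness holds up to $T_*$. Suppose $T_*<T_1$ and $v$ is bounded on $[0,T_*)$. The energy estimate for time differences of $v$ then bounds $\|\p_tv\|_2$, and hence $\|v\|_{H^1}$, up to $T_*$. So $v(T_*)$ satisfies \eqref{comp}. Restarting at $T_*$ contradicts the definition of $T_*$.

\step{Step 2. Strong solutions are bounded.}
Fix $t<T_*$, so that $\|\p_tv\|_2+\|v\|_{H^1}\le C$ on $[0,t]$. By scaling and Lemma \ref{ineq}, in the units of stage $n$,
\[
\|\p_tv\|_{L^2(\Omega_n)}\le CK^{-3n/2},\qquad\|v\|_{H^1(\Omega_n)}\le CK^{-n/2}.
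\]
So $v$ solves the steady Stokes system with a force whose $L^{3/2}(\Omega_n)$ norm is at most $CK^{-n}$ in these units. By \eqref{steady}, $[b]_n\le CK^{-n}$. We apply the local $W^{2,3/2}$ estimate for the Stokes system with \eqref{slip} \cite{AR}, and the embedding $W^{2,3/2}\subset L^\infty$ in two variables. This gives $|b|\le CK^{-n}$ on $\Omega_n$. In the original units, $b$ is bounded.

Now test the equation for $h$ with $h^5$, truncated to grow linearly for large $h$. After the truncation is removed, the estimate reads
\[
\frac d{dt}\int r^2h^6+3\int r^2|\na h^3|^2\le C\|rh^3\|_2\|h^3\|_2\le\int r^2|\na h^3|^2+C\int r^2h^6,
\]
by Lemma \ref{ineq}. So $\int r^2h^6\le C$ on $[0,t]$. In the units of stage $n$ this gives $\|h\|_{L^6(\Omega_n)}\le CK^{-7n/6}$. The local $L^\infty$ estimate for the Neumann problem for $\dv(r^2\na h)$, with right side in $L^{3/2}$, yields $|h|\le CK^{-n}$ on $\Omega_n$. In the original units, $v_\theta$ is bounded.
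\end{proof}

\end{document}
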